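\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\le{\leqslant}\def\ge{\geqslant}\def\eps{\varepsilon}
\def\d{\,{\rm d}}
\def\bC{\mathbb C}\def\bE{\mathbb E}\def\bN{\mathbb N}
\def\bQ{\mathbb Q}\def\bR{\mathbb R}\def\bZ{\mathbb Z}
\def\ba{\mathbf a}\def\bb{\mathbf b}\def\bc{\mathbf c}\def\bff{\mathbf f}
\def\bF{\mathbf F}\def\bG{\mathbf G}\def\bh{\mathbf h}\def\bj{\mathbf j}
\def\bfm{\mathbf m}\def\bp{\mathbf p}\def\bt{\mathbf t}\def\bu{\mathbf u}
\def\bv{\mathbf v}\def\bx{\mathbf x}\def\by{\mathbf y}\def\bz{\mathbf z}
\def\bzero{\mathbf 0}
\def\balp{{\boldsymbol\alpha}}\def\bbet{{\boldsymbol\beta}}
\def\bgam{{\boldsymbol\gamma}}\def\btau{{\boldsymbol\tau}}
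\def\bmu{{\boldsymbol\mu}}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cI{\mathcal I}
\def\cJ{\mathcal J}\def\cT{\mathcal T}\def\cV{\mathcal V}
\def\fJ{\mathfrak J}\def\fM{\mathfrak M}\def\fm{\mathfrak m}
\def\fS{\mathfrak S}\def\fU{\mathfrak U}
\def\meas{\operatorname{meas}}\def\rank{\operatorname{rank}}

\begin{document}
\title{Diophantine inequalities in arbitrary sets and in primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bff$ be a system of $R$ real polynomials of degree $d\ge2$ in $n\ge d^22^{d+3}R$ variables, whose leading forms are a nonsingular system. Under an irrationality condition on the mixed terms, we show that the values of $\bff$ on an arbitrary product set are locally equidistributed, with a power saving, at suitable scales. This yields a version of the Oppenheim conjecture, in every degree, in which the variables are confined to any sequence with gaps $O(x^\delta)$. Without that condition, we obtain an asymptotic formula for the number of prime solutions to simultaneous equations and inequalities.
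\end{abstract}
\maketitle

\section{Introduction}

The Oppenheim conjecture, proved by Margulis \cite{Mar}, asserts that a nondegenerate indefinite irrational quadratic form in at least three variables takes a dense set of values at integer points. We ask what remains true if the degree is raised, if several polynomials are considered at once, and above all if the variables are restricted. For an equation, a restriction on the variables can introduce congruence obstructions. We shall find that for a wide class of inequalities the arithmetic nature of the restriction is irrelevant.

Throughout, $\bff=(f_1,\ldots,f_R)$ is a system of real polynomials of degree $d\ge2$ in $n$ variables, with leading forms $\bF=(F_1,\ldots,F_R)$. We write $\bff(\bx)=\sum_\bj\bc_\bj\bx^\bj$, where $\bc_\bj\in\bR^R$, and we put
\[ \rho_0=d(d-1)2^{d+2}R. \]

\begin{defn}
The \emph{rank} of a form $\Phi$ in $m$ variables is the codimension in $\bC^m$ of the variety $\nabla\Phi=\bzero$. Let $\rho(\bF)$ be the least rank of $\bu\cdot\bF$ for $\bu\in\bR^R\setminus\{\bzero\}$. We say that $\bF$ has \emph{large rank} if $2\rho(\bF)-n>2\rho_0+8$, or if $R=1$ and $\rho(\bF)>2\rho_0+8$.
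\end{defn}

Call $\bF$ \emph{nonsingular} if its Jacobian has rank $R$ at each of its nontrivial complex zeros. In that case $\rho(\bF)\ge n-R+1$. Indeed, if $u_1\ne0$, say, then the cone $\nabla(\bu\cdot\bF)=\bzero$ meets $F_2=\cdots=F_R=0$ only at the origin. Thus every nonsingular system in
\begin{equation}\label{nvars}
n\ge d^22^{d+3}R
\end{equation}
variables has large rank.

\begin{defn}
Let $\cJ$ be the set of $\bj$ for which $\bx^\bj$ has degree $d$ and involves at least two variables. We say that $\bF$ satisfies the \emph{mixed irrationality condition} if for each $\balp\in\bR^R\setminus\{\bzero\}$ there is some $\bj\in\cJ$ with $\balp\cdot\bc_\bj\notin\bQ$. For $\omega>0$, a positive integer $P$ is \emph{$\omega$-good} if every nonzero $\bfm\in\bZ^\cJ$ with $|\bfm|\le P^\omega$ is at distance greater than $1/P$ from the subspace
\[ \cV=\{(\balp\cdot\bc_\bj)_{\bj\in\cJ}:\balp\in\bR^R\}. \]
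\end{defn}

For a single form, the condition says only that two mixed monomials have coefficients in irrational ratio. There are then infinitely many $\frac13$-good integers. For a system with algebraic coefficients satisfying the condition, there is some $\omega$ for which all large integers are $\omega$-good (see Lemma \ref{good}).

Write $[P]=\{1,\ldots,P\}$. For sets $\cA_1,\ldots,\cA_n\subseteq[P]$, we measure the density of values near $\btau\in\bR^R$ by
\[
\cD(\btau,\eta)=(2\eta)^{-R}\,\#\{\bx\in\cA_1\times\cdots\times\cA_n:|\bff(\bx)-\btau|<\eta\}.
\]
The values of $\bff$ have size $O(P^d)$. Our first theorem states that their density in a tiny window can be read off from a window of nearly this full size. Nothing is assumed about the sets.

\begin{thm}\label{sets}
Let $\bF$ have large rank and satisfy the mixed irrationality condition. Let $0<\theta<1$ and $\omega>0$. Then there exists $\delta=\delta(n,d,R,\theta,\omega)>0$ such that if $P$ is $\omega$-good and $P^{-\delta}\le\eta\le P^{d-\theta}$ then
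\[ \cD(\btau,\eta)=\cD(\btau,P^{d-\theta})+O(P^{n-dR-\delta}), \]
uniformly in $\eta$, in $\btau\in\bR^R$ and in $\cA_1,\ldots,\cA_n\subseteq[P]$.
\end{thm}

We deduce an analogue of the Oppenheim conjecture for thin sets.

\begin{cor}\label{thin}
Let $\bF$ have large rank, satisfy the mixed irrationality condition, and have a nonsingular zero in $(0,\infty)^n$. If $R\ge2$, assume also that $\bF$ has algebraic coefficients. Then for each $\theta\in(0,1)$ there exists $\delta>0$ with the following property. Let $\cA_1,\ldots,\cA_n\subseteq\bN$ satisfy
\begin{equation}\label{spread}
\#\bigl(\cA_i\cap(x,x+x^{1-\theta}]\bigr)\ge x^{1-\theta-\delta}
\end{equation}
for all large $x$. Then for every $\btau\in\bR^R$ the inequality $|\bff(\bx)-\btau|<|\bx|^{-\delta}$ has infinitely many solutions $\bx\in\cA_1\times\cdots\times\cA_n$.
\end{cor}

This covers every sequence whose gaps are $O(x^{\delta/2})$, such as $\lfloor m^c\rfloor$ with $c$ close to $1$. Taking $\theta=1/4$, it also covers every set which retains a proportion $x^{-\delta/2}$ of the primes in each interval $(x,x+x^{3/4}]$.

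Two examples show that hypotheses of this kind are needed. First let $F=F_0+\lambda x_1^d$, where $F_0$ is integral and $\lambda\notin\bQ$. The set of $x_1$ with $\|\lambda x_1^d\|>1/4$ has bounded gaps, yet $|F(\bx)|>1/4$ whenever $x_1$ belongs to it. So irrationality in the diagonal terms is not enough. Next let
\[ F=(2n-1)\sum_ix_i^2-2\Bigl(\sum_ix_i\Bigr)^2+\sqrt2\,x_1x_2, \]
and let $\cA$ consist of those $x$ which are divisible by the largest power of two not exceeding $x^{2/3}$. This form satisfies our hypotheses when $n$ is large, and is positive at nonzero boundary points of the positive orthant. If $\bx\in\cA^n$ is large and $|F(\bx)|\le1$, then all of the $x_i$ are therefore comparable, so $\bx=q\by$ with $\by\in\bN^n$ and $q\asymp|\bx|^{2/3}$. But then $|F(\bx)|\gg q^2|\by|^{-2}\gg|\bx|^{2/3}$, which is absurd. So polynomial growth of the sequence is not enough either.

For the primes we can dispense with the mixed irrationality condition, and allow equations alongside the inequalities.

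\begin{defn}
Let $0\le r\le R$. The system $\bff$ has \emph{type $r$} if $f_1,\ldots,f_r\in\bZ[\bx]$, and if $\balp\cdot\bff$ has an irrational non-constant coefficient whenever $\alpha_{r+1},\ldots,\alpha_R$ are not all zero.
\end{defn}

This is merely a normalisation. Suppose that the $F_j$ are linearly independent. The $\balp$ for which $\balp\cdot(\bff-\bff(\bzero))\in\bQ[\bx]$ form a vector space over $\bQ$, and a basis for it is linearly independent over $\bR$. On scaling this basis and completing it to one of $\bR^R$, we obtain an invertible affine map taking $\bff$ to a system of some type $r$.

Let $\bff$ have type $r$, let $\btau\in\bZ^r\times\bR^{R-r}$ and let $\eta>0$. Denote by $N(P,\btau)$ the sum of $(\log p_1)\cdots(\log p_n)$ over primes $p_1,\ldots,p_n\le P$ such that
\begin{equation}\label{system}
f_j(\bp)=\tau_j\quad(1\le j\le r),\qquad|f_j(\bp)-\tau_j|<\eta\quad(r<j\le R).
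\end{equation}
We regard $\bb\in(\bQ/\bZ)^r$ as having $R$ coordinates, of which the last $R-r$ vanish. If $\bb$ has order $q$, let $C(\bb)$ be the average of $e(\bb\cdot\bff(\bx))$ over $\bx\in((\bZ/q\bZ)^\times)^n$. Put
\[ I(\bgam)=\int_{[0,1]^n}e(\bgam\cdot\bF(\bt))\d\bt, \]
and define the singular series and singular integral by
\[
\fS(\btau)=\sum_{\bb\in(\bQ/\bZ)^r}C(\bb)e(-\bb\cdot\btau),\qquad
\fJ(\bmu)=\int_{\bR^R}I(\bgam)e(-\bgam\cdot\bmu)\d\bgam.
\]

\begin{thm}\label{primes}
Let $\bF$ have large rank, let $\bff$ have type $r$, and fix $\eta>0$. Then $\fS$ and $\fJ$ converge absolutely, and as $P\to\infty$ we have
\[ N(P,\btau)=(2\eta)^{R-r}\fS(\btau)\fJ(P^{-d}\btau)P^{n-dR}+o(P^{n-dR}), \]
uniformly in $\btau$. The function $\fJ$ is continuous, and $\fJ(\bmu)>0$ if $\bF(\bt)=\bmu$ has a nonsingular solution in $(0,1)^n$. We have $\fS(\btau)>0$ if the $r$ equations in \eqref{system} have a nonsingular solution in $(\bZ_p^\times)^n$ for every prime $p$.
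\end{thm}

Note that $\fS=1$ when $r=0$. Suppose that $\bF$ has large rank and a nonsingular zero in $(0,\infty)^n$. It follows that the values of $\bff$ at prime points are dense in $\bR^R$ if and only if no nontrivial real combination of the $f_j$ has all of its non-constant coefficients rational. No diophantine condition is imposed on the coefficients.

The analytic theory of diophantine inequalities began with the work of Davenport and Heilbronn \cite{DH} on diagonal forms. Bentkus and G\"otze \cite{BG} handled general quadratic forms in many variables, and their ideas were carried over to diagonal forms of higher degree by Freeman \cite{Fre} and to systems of quadratic forms by M\"uller \cite{Mul}. Schmidt \cite{Sch} showed that forms of odd degree in enough variables take small values. Chow \cite{Cho} obtained asymptotic formulae for rational systems with an irrational shift. Rydin Myerson \cite{RMthesis,RM} reduced the study of systems of forms to an auxiliary inequality, which he treated in degree at most three and for forms in general position. All of this concerns unrestricted integer variables.

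Diagonal inequalities in primes are classical (see \cite{Vau}), but we know of no published result on general real forms of higher degree in primes or in thin sets. The closest work is on equations. Cook and Magyar \cite{CM} proved a version of Birch's theorem \cite{Bir} in primes, and Liu and Zhao \cite{LZ} showed that $4^{d+2}d^2R^5$ variables suffice for a nonsingular system; this may be compared with \eqref{nvars}. Liu and Xie \cite{LX} allow equations of differing degrees, which we do not treat. We have not tried to optimise \eqref{nvars}, and our values of $\delta$ are very small.

Both theorems rest on Theorem \ref{mean}, a mean value estimate of the correct order of magnitude for exponential sums with an arbitrary bounded weight on each variable. We view such a sum as a matrix coefficient of an operator which does not involve most of the weights. The operators attached to different frequencies are almost orthogonal, so the Cotlar--Stein lemma applies. For rational forms, mean values with arbitrary weights were estimated in \cite[\S\S4--5]{LZ} by repeated use of Cauchy's inequality. To establish almost orthogonality we use the repulsion principle of \cite{BG,Mul,RM}, together with a bound for the auxiliary inequality that holds in every degree.

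In \S\ref{prelim} we collect the results that we need from the literature. In \S\ref{weyl} we estimate Weyl sums with real coefficients, and in \S\ref{mv} we prove the mean value estimate. Theorem \ref{sets} and Corollary \ref{thin} are proved in \S\ref{arb}, and Theorem \ref{primes} in \S\ref{af}.

We write $e(x)=e^{2\pi ix}$, $|\bx|$ for the supremum norm, and $\|x\|$ for the distance from $x$ to $\bZ$. The letter $P$ denotes a positive integer, and $\bE$ denotes an average in which each coordinate runs over $[P]$. Statements involving $\eps$ hold for every $\eps>0$. Implicit constants may depend on the polynomials and on fixed parameters, but never on $P$, on $\btau$, or on the sets and weights.

\section{Preliminaries}\label{prelim}

We begin with our kernel functions. We write $\widehat K(\balp)=\int K(\bt)e(-\balp\cdot\bt)\d\bt$.

\begin{lemma}\label{kernel}
Let $m\in\bN$, and let $\eta,T>0$ with $\eta T\ge1$. Let $U$ be the indicator function of $(-\eta,\eta)^m$. There are continuous integrable functions $K_-\le U\le K_+$ such that $\widehat K_\pm$ is supported in $[-T,T]^m$ and $\int(K_+-K_-)\ll_m\eta^{m-1}T^{-1}$. In particular
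\begin{equation}\label{Khat}
\widehat K_\pm(\balp)\ll\eta^m,\qquad
\widehat K_\pm(\balp)=(2\eta)^m\bigl(1+O(\eta|\balp|+(\eta T)^{-1})\bigr).
\end{equation}
\end{lemma}

\begin{proof}
For $m=1$ take Selberg's functions $\chi_\pm$, whose integrals are $2\eta\pm1/T$ (see \cite{Vaa}). In general put
\[
K_+(\bt)=\prod_i\chi_+(t_i),\qquad
K_-(\bt)=K_+(\bt)-\sum_j(\chi_+-\chi_-)(t_j)\prod_{i\ne j}\chi_+(t_i).
\]
To obtain \eqref{Khat}, compare $\widehat K_\pm$ with $\widehat U$.
\end{proof}

The next lemma is Weyl's inequality in several variables, in a form free of logarithms. It is the case of \cite[Theorem 8.6]{GT} in which the nilmanifold is $\bR/\bZ$ and the sides of the box are equal.

\begin{lemma}\label{inverse}
For $m,d\in\bN$ there exists $C_0\ge1$ as follows. Let $g=\sum_\bj g_\bj\bx^\bj$ be a real polynomial of degree at most $d$ in $m$ variables, let $0<\sigma\le1/2$, and suppose that $|\bE_\bx e(g(\bx))|\ge\sigma$. Then there is a positive integer $q\le\sigma^{-C_0}$ such that
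\[ \|qg_\bj\|\le\sigma^{-C_0}P^{-(j_1+\cdots+j_m)}\qquad(\bj\ne\bzero). \]
\end{lemma}

We use the Cotlar--Stein lemma \cite[Chapter VII]{Ste} in its integral form. Here $\|\cdot\|$ is the operator norm.

\begin{lemma}\label{cotlar}
Let $E$ have finite measure. Let $\cT_\balp$ $(\balp\in E)$ be a bounded measurable family of operators between two finite-dimensional Hilbert spaces. Suppose that
\[
\int_E\|\cT_\balp^*\cT_\bbet\|^{1/2}\d\bbet\le A,\qquad
\int_E\|\cT_\balp\cT_\bbet^*\|^{1/2}\d\bbet\le A
\]
for all $\balp\in E$. Then $\cT=\int_E\cT_\balp\d\balp$ has norm at most $A$.
\end{lemma}

\begin{proof}
Expand $(\cT^*\cT)^k$ as an integral of products of $2k$ operators. Group adjacent factors in pairs, in each of the two possible ways, and take the geometric mean of the resulting bounds. This gives $\|\cT\|^{2k}\le\meas(E)A^{2k-1}\sup\|\cT_\balp\|$. Now let $k\to\infty$.
\end{proof}

Finally we need an approximation to the von Mangoldt function $\Lambda$. For $w\ge2$ put
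\[ W=\prod_{p\le w}p,\qquad\Lambda_w(x)=\frac W{\varphi(W)}1_{(x,W)=1}, \]
so that $0\le\Lambda_w\ll\log w$. For $a:[P]\to\bC$, let $\|a\|_*$ be the supremum of $|\bE_xa(x)e(g(x))|$ over real polynomials $g$ of degree at most $d$.

\begin{lemma}\label{cramer}
There exist $c_1=c_1(d)>0$ and a function $z=z(P)$, with $z\to\infty$ and $\log z\ll\log P$, such that for large $P$ and every fixed $A>0$ we have
\[
\|\Lambda-\Lambda_z\|_*\ll(\log P)^{-A},\qquad
\|\Lambda_{w'}-\Lambda_w\|_*\ll w^{-c_1}\quad(2\le w\le w'\le z).
\]
\end{lemma}

The first bound is \cite[(3.1)]{KMTT}, where $\log z$ is a small power of $\log P$; it is derived from \cite{MSTT}. The second follows from the stability of the functions $\Lambda_w$ in the Gowers $U^{d+1}$ norm, which dominates $\|\cdot\|_*$. This is proved in \cite[\S4]{KMTT}, refining \cite[Proposition 1.2]{TT}.

\section{Weyl sums with real coefficients}\label{weyl}

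In this section $\bG=(G_1,\ldots,G_R)$ is a fixed system of real forms of degree $d$ in $m$ variables, and $\rho$ is an integer with $1\le\rho\le\rho(\bG)$. For $\bu\in\bR^R$ and $\bh=(\bh_1,\ldots,\bh_{d-1})\in(\bR^m)^{d-1}$, write
\[ \Gamma_\bu(\bh)=\partial_{\bh_1}\cdots\partial_{\bh_{d-1}}\nabla(\bu\cdot\bG)\in\bR^m. \]
Our first task is to bound the measure of the set where $\Gamma_\bu$ is small. The exponent is the one suggested by bounds for log canonical thresholds \cite{dFEM}, but we need an estimate over the reals that is uniform in $\bu$. We use a determinant, in the spirit of the pull-back formula for the transfinite diameter \cite{BC,DR}. The points in the next lemma are chosen as in Radon's interpolation scheme \cite{Rad}.

Let $M=M(k,D)$ be the number of monomials of degree at most $D$ in $v_1,\ldots,v_k$. The exponents of any one variable in these monomials add up to
\[ B=B(k,D)=DM/(k+1). \]

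\begin{lemma}\label{vandermonde}
Let $E\subseteq[0,1]^k$ be a closed set of measure $\lambda>0$. Then there are $\bv_1,\ldots,\bv_M\in E$ such that
\[ |\det(\mu(\bv_i))_{\mu,i}|\gg_{k,D,\eps}\lambda^{B+\eps}, \]
where $\mu$ runs over the monomials of degree at most $D$.
\end{lemma}

\begin{proof}
A subset of $\bR$ of measure $\lambda$ contains $D+1$ points whose mutual distances are $\gg\lambda$. Vandermonde's formula therefore settles the case $k=1$, and we proceed by induction on $k$.

By a dyadic decomposition there are $\lambda_1,\lambda_2\in(0,1]$, with $\lambda_1\lambda_2\gg\lambda/\log(2/\lambda)$, such that the slice $v_1=t$ of $E$ has measure at least $\lambda_2$ for all $t$ in a set of measure $\lambda_1$. Choose $t_0,\ldots,t_D$ in that set, with mutual distances $\gg\lambda_1$. On the slice $v_1=t_i$, take the points supplied by the inductive hypothesis for degree $D-i$.

For each monomial $\mu'$ in $v_2,\ldots,v_k$ of degree at most $D-i$, replace $v_1^i\mu'$ by $\mu'\prod_{l<i}(v_1-t_l)$. This leaves the determinant unchanged and makes the matrix block triangular. The absolute value of the determinant is thus
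\[
\gg\prod_{i=0}^D\lambda_1^{iM(k-1,D-i)}\lambda_2^{B(k-1,D-i)+\eps}
=\lambda_1^B\lambda_2^{B+(D+1)\eps}\ge(\lambda_1\lambda_2)^{B+(D+1)\eps}.
\]
As $\eps$ is arbitrary, this suffices.
\end{proof}

\begin{lemma}\label{sublevel}
Uniformly for $|\bu|=1$ and $\sigma>0$, we have
\[ \meas\{\bh:|\bh|\le1,\ |\Gamma_\bu(\bh)|\le\sigma\}\ll\min(1,\sigma)^{\rho/(d-1)-\eps}. \]
\end{lemma}

\begin{proof}
We may assume that $\sigma\le1$. By compactness, we may confine $\bu$ to a small neighbourhood of a fixed $\bu_0$. The cone $\nabla(\bu_0\cdot\bG)=\bzero$ has dimension at most $m-\rho$. A generic real linear map $L:\bR^\rho\to\bR^m$ therefore has the property that $\nabla(\bu_0\cdot\bG)(L\bv)\ne\bzero$ for all nonzero $\bv\in\bC^\rho$. For $\bh\ll1$, put
\[
(\psi_1(\bv),\ldots,\psi_m(\bv))=\Gamma_\bu(\bh_1+L\bv,\ldots,\bh_{d-1}+L\bv),
\]
and let $E$ be the set of $\bv\in[0,1]^\rho$ such that $|\psi_j(\bv)|\le\sigma$ for all $j$. By translation invariance and Fubini's theorem, it suffices to prove that $\lambda=\meas(E)$ is $O(\sigma^{\rho/(d-1)-\eps})$, uniformly in $\bh$ and $\bu$.

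The part of $\psi_j$ of degree $d-1$ is $\phi_j(\bv)=(d-1)!\,(\partial_j(\bu\cdot\bG))(L\bv)$. When $\bu=\bu_0$, the Nullstellensatz gives $N\ge d-1$ such that the linear map $(g_j)\mapsto\sum_jg_j\phi_j$, from tuples of forms of degree $N-d+1$ to forms of degree $N$, is surjective. For $\bu$ near $\bu_0$ it has a bounded right inverse. Hence each monomial $\mu$ of degree $k\ge N$ can be written as
\[ \mu=\sum_j\sum_{\mu'}g_{j,\mu'}\,\mu'\phi_j, \]
where $\mu'$ runs over monomials of degree $k-d+1$, and the $g_{j,\mu'}$ are bounded real numbers. Define polynomials $Q_\mu$ recursively by putting $Q_\mu=\mu$ if $\deg\mu<N$, and otherwise
\[ Q_\mu=\sum_j\sum_{\mu'}g_{j,\mu'}\,Q_{\mu'}\psi_j. \]
By induction, $Q_\mu-\mu$ has smaller degree than $\mu$, and
\[ Q_\mu(\bv)\ll_\mu\sigma^{(\deg\mu-N)/(d-1)}\qquad(\bv\in E). \]

Fix $D$, and suppose that $\lambda>0$. Replacing each $\mu$ by $Q_\mu$ does not alter the determinant in Lemma \ref{vandermonde}, applied with $k=\rho$. The degrees of the monomials add up to $\rho B$, so
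\[ \lambda^{B+1}\ll_D\sigma^{(\rho B-NM)/(d-1)}. \]
Since $M/B=(\rho+1)/D$, the result follows on taking $D$ large.
\end{proof}

For $\bbet\in\bR^R$ we define
\[ \Omega(\bbet)=\Omega_\bG(\bbet)=\sup P^{-m}\Bigl|\sum_{\bx\in\cB}e(\bbet\cdot\bG(\bx)+g(\bx))\Bigr|. \]
The supremum is over all real polynomials $g$ of degree less than $d$, and over all boxes $\cB$ whose sides consist of at most $P$ consecutive integers. Note that $\Omega\le1$, and that $\Omega$ is lower semicontinuous.

\begin{lemma}\label{small}
Let $0<\kappa<\rho\,2^{1-d}/(d-1)$. Then for $\bbet\ne\bzero$ we have
\[ \Omega(\bbet)\ll(P^d|\bbet|)^{-\kappa}+|\bbet|^{\kappa/(d-1)}. \]
\end{lemma}

\begin{proof}
Let $c$ be a small positive constant, and put
\[
H=\min\bigl(P^d|\bbet|/c,\ (c/|\bbet|)^{1/(d-1)}\bigr),\qquad
Q=\bigl\lfloor(cH^{1-d}/|\bbet|)^{1/d}\bigr\rfloor.
\]
We must show that $\Omega(\bbet)\ll H^{-\kappa}$, and so we may assume that $H\ge1$. We have $Q\ge1$ and $QH\le P$. Moreover $\bgam=Q^d\bbet$ satisfies
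\[ 2^{-d}cH^{1-d}\le|\bgam|\le cH^{1-d}. \]
Split each side of $\cB$ into $O(P/H)$ progressions of common difference $Q$, each with at most $H$ terms. It then suffices to show that
\[ S=\sum_\by e(\bgam\cdot\bG(\by)+g_1(\by))\ll H^{m-\kappa}, \]
where $\deg g_1<d$ and $\by$ runs over a box with at most $H$ integers on each side.

Weyl differencing (see \cite[\S2]{Bir}, or \cite[Lemmas 3.1 and 3.5]{LZ}) gives
\[ (H^{-m}|S|)^{2^{d-1}}\ll H^{-(d-1)m+\eps}\mathcal N, \]
where $\mathcal N$ counts the integral $\bh$ with $|\bh|\le H$ for which $\Gamma_\bgam(\bh)$ is within $1/H$ of $\bZ^m$. As $c$ is small we have $|\Gamma_\bgam(\bh)|\le1/2$, so in fact $|\Gamma_\bgam(\bh)|\le1/H$. With $\bu=\bgam/|\bgam|$, this says that $\Gamma_\bu(\bh)\ll H^{d-2}$. The same bound persists on the unit cube centred at $\bh$. Rescaling by $2H$ and applying Lemma \ref{sublevel} with $\sigma\asymp1/H$, we obtain
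\[ \mathcal N\ll H^{(d-1)m-\rho/(d-1)+\eps}. \]
This completes the proof.
\end{proof}

We now apply the repulsion principle, as in \cite[\S\S2--3]{RM}.

\begin{cor}\label{integral}
There exists $\nu=\nu(d,R)\in(0,1/4)$ such that if $\rho(\bG)>\rho_0$ then
\[ \int_{|\bbet|\le1}\Omega_\bG(\bbet)^\nu\d\bbet\ll P^{-dR}. \]
\end{cor}

\begin{proof}
Take $\rho=\rho_0+1$. In Lemma \ref{small} we may then fix $\kappa>8dR$, and we choose $\nu$ with $2dR/\kappa<\nu<1/4$.

Multiply a sum occurring in $\Omega(\bbet)$, with variable $\bx$, by the conjugate of a sum occurring in $\Omega(\bbet')$, with variable $\bx+\bt$. There are at most $(2P)^m$ values of $\bt$. For each of them $\bx$ runs over a box, and the part of the phase of degree $d$ is $(\bbet-\bbet')\cdot\bG(\bx)$. Therefore
\[ \Omega(\bbet)\Omega(\bbet')\le2^m\Omega(\bbet-\bbet'). \]
Let $0<t<1$, and suppose that $\Omega(\bbet),\Omega(\bbet')>t$. By Lemma \ref{small},
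\[
\text{either}\quad|\bbet-\bbet'|\ll t^{-2/\kappa}P^{-d}\quad\text{or}\quad|\bbet-\bbet'|\gg t^{2(d-1)/\kappa}.
\]
Cover $[-1,1]^R$ by $O(t^{-2(d-1)R/\kappa})$ cubes, so small that the second alternative cannot occur within any one of them. In each cube, the set where $\Omega>t$ has measure $O(t^{-2R/\kappa}P^{-dR})$. The integral in question is therefore
\[ \ll P^{-dR}\int_0^1t^{\nu-1-2dR/\kappa}\d t\ll P^{-dR}. \qedhere \]
\end{proof}

\section{A mean value estimate}\label{mv}

From now on $\bF$ has large rank. In particular, the $F_j$ are linearly independent. Given a partition of $\{1,\ldots,n\}$ into sets $X$, $Y$ and $Z$, we write $\bx$, $\by$ and $\bz$ for the corresponding groups of variables.

\begin{lemma}\label{partition}
Let $Z\subseteq\{1,\ldots,n\}$ have one or two elements. Then its complement can be partitioned into $X$ and $Y$ in such a way that the systems
\[
\bG=\bF(\bx,\by,\bzero)-\bF(\bzero,\by,\bzero),\qquad
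\bG'=\bF(\bx,\by,\bzero)-\bF(\bx,\bzero,\bzero)
\]
satisfy $\rho(\bG)>\rho_0$ and $\rho(\bG')>\rho_0$.
\end{lemma}

\begin{proof}
Let $V$ be the complement of $Z$, let $\bu\ne\bzero$, and let $\Phi$ be the restriction of $\bu\cdot\bF$ to $\bz=\bzero$. For $X\subseteq V$, let $s(X)$ be the codimension in $\bC^V$ of the cone given by $\partial_j\Phi=0$ $(j\in X)$. By the affine dimension theorem, $s$ is subadditive and $s(X)\le\#X$. Imposing the $2\#Z$ further equations $\bz=\bzero$ and $\partial_j(\bu\cdot\bF)=0$ $(j\in Z)$ shows that $s(V)\ge\rho(\bF)-4$.

For $j\in X$ we have $\partial_j(\bu\cdot\bG)=\partial_j\Phi$, so $\rank(\bu\cdot\bG)\ge s(X)$. Likewise $\rank(\bu\cdot\bG')\ge s(Y)$. If $2\rho(\bF)-n>2\rho_0+8$, choose any partition with $\#X,\#Y\le n/2$. Then for every $\bu$ both $s(X)$ and $s(Y)$ are at least $\rho(\bF)-4-n/2>\rho_0$. Otherwise $R=1$, and $s$ does not depend on $\bu$. In that case add elements to $X$ one at a time until $s(X)=\rho_0+1$. Then $s(Y)\ge\rho(\bF)-\rho_0-5>\rho_0$.
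\end{proof}

For weights $\ba=(a_1,\ldots,a_n)$, where $a_i:[P]\to\bC$, we put
\[ S(\balp;\ba)=\bE_{x_1,\ldots,x_n}\,a_1(x_1)\cdots a_n(x_n)\,e(\balp\cdot\bff(x_1,\ldots,x_n)). \]
We write $S(\balp;a)$ if all of the weights equal $a$. The cancellation available from the variables in $Z$ is measured by
\[
\Delta_Z(\balp)=\Bigl(\bE_{x_i\,(i\notin Z)}\Bigl|\bE_{x_i\,(i\in Z)}\,e(\balp\cdot\bff(x_1,\ldots,x_n))\prod_{i\in Z}a_i(x_i)\Bigr|^2\Bigr)^{1/2}.
\]

\begin{thm}\label{mean}
There exists $c_2=c_2(d,R)>0$ as follows. Let $|a_i|\le1$ for all $i$, let $Z$ have one or two elements, and let $\sigma>0$. Let $E$ be a measurable subset of a unit cube in $\bR^R$, on which $\Delta_Z\le\sigma$. Then
\[ \int_E|S(\balp;\ba)|\d\balp\ll\sigma^{c_2}P^{-dR}. \]
The implicit constant depends only on $\bF$.
\end{thm}

Since $\Delta_Z\le1$, the integral over an entire unit cube is always $O(P^{-dR})$.

\begin{proof}
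Take $X$ and $Y$ from Lemma \ref{partition}, and let $a_X(\bx)$, $a_Y(\by)$ and $a_Z(\bz)$ be the products of the weights in each group. Equip $[P]^X$ and $[P]^Y$ with uniform probability measure, and define $\cT_\balp:L^2([P]^Y)\to L^2([P]^X)$ by
\[
(\cT_\balp g)(\bx)=\bE_\by k_\balp(\bx,\by)g(\by),\qquad
k_\balp(\bx,\by)=\bE_\bz a_Z(\bz)e(\balp\cdot\bff(\bx,\by,\bz)).
\]
Then $S(\balp;\ba)=\langle\cT_\balp a_Y,\overline{a_X}\rangle$. The Hilbert--Schmidt norm of $\cT_\balp$ is $\Delta_Z(\balp)$, so $\|\cT_\balp\|\le\sigma$ for $\balp\in E$.

Bounding by the Hilbert--Schmidt norm again, we have
\[
\|\cT_\balp^*\cT_\bbet\|^2\le\bE_{\bx,\bx',\by,\by'}\,\overline{k_\balp(\bx,\by)}\,k_\bbet(\bx,\by')\,k_\balp(\bx',\by)\,\overline{k_\bbet(\bx',\by')}.
\]
Open the four kernels, with variables $\bz_1,\ldots,\bz_4$, and write $\by'=\by+\bt$. Fix $\bx'$, $\bt$ and the $\bz_i$. What remains is an unweighted sum over $(\bx,\by)$ in a box, with phase
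\[
-\balp\cdot\bff(\bx,\by,\bz_1)+\bbet\cdot\bff(\bx,\by+\bt,\bz_2)
+\balp\cdot\bff(\bx',\by,\bz_3)-\bbet\cdot\bff(\bx',\by+\bt,\bz_4).
\]
The part of this of degree $d$ in $(\bx,\by)$ is $(\bbet-\balp)\cdot\bG(\bx,\by)$. Hence
\[ \|\cT_\balp^*\cT_\bbet\|^2\ll\Omega_\bG(\bbet-\balp). \]
With $\nu$ as in Corollary \ref{integral}, it follows that for $\balp,\bbet\in E$ we have
\[
\|\cT_\balp^*\cT_\bbet\|^{1/2}\ll\min\bigl(\sigma,\Omega_\bG(\bbet-\balp)^{1/4}\bigr)\le\sigma^{1-4\nu}\Omega_\bG(\bbet-\balp)^\nu.
\]
By that corollary, the integral of this over $\bbet\in E$ is $O(\sigma^{1-4\nu}P^{-dR})$. Interchanging $X$ and $Y$, and using $\bG'$, we obtain the same bound for $\cT_\balp\cT_\bbet^*$.

Finally, choose a measurable function $\zeta$ of modulus one such that $\zeta(\balp)S(\balp;\ba)=|S(\balp;\ba)|$. Since $a_X$ and $a_Y$ have norm at most one, Lemma \ref{cotlar} yields
\[
\int_E|S(\balp;\ba)|\d\balp\le\Bigl\|\int_E\zeta(\balp)\cT_\balp\d\balp\Bigr\|\ll\sigma^{1-4\nu}P^{-dR}.
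\]
We may therefore take $c_2=1-4\nu$.
\end{proof}

\section{Arbitrary sets}\label{arb}

In this section $\bF$ satisfies the mixed irrationality condition. In particular, the linear map $\balp\mapsto(\balp\cdot\bc_\bj)_{\bj\in\cJ}$ is injective.

\subsection{Local equidistribution}
Here we prove Theorem \ref{sets}. We may suppose that $P$ is large. Let $a_i$ be the indicator function of $\cA_i$, and abbreviate $S(\balp;\ba)$ to $S(\balp)$. Let $C_0$ be as in Lemma \ref{inverse} with $m=n+2$, and put $C_1=4C_0\#\cJ$. Choose $\xi>0$ and then $\delta>0$ so that
\begin{equation}\label{params}
(C_1+1)\xi<\min(\omega,\theta/2),\qquad(2R+1)\delta\le\min(1,c_2)\,\xi.
\end{equation}
With $T=P^{2\delta}$, our major arc and minor arcs are
\[
\fM=\{\balp\in\bR^R:|\balp|\le P^{\theta/2-d}\},\qquad
\fm=\{\balp\in\bR^R:P^{\theta/2-d}<|\balp|\le T\}.
\]

\begin{lemma}\label{minor1}
If $\balp\in\fm$ then $\Delta_Z(\balp)\le P^{-\xi}$ for some set $Z$ with two elements.
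\end{lemma}

\begin{proof}
Suppose not. Let $\bj\in\cJ$, and let $Z=\{i,k\}$, where $x_i$ and $x_k$ are distinct variables occurring in $\bx^\bj$. Write $g(x_i,x_k)$ for $\balp\cdot\bff$, suppressing the other variables. Two applications of Cauchy's inequality remove the weights $a_i$ and $a_k$, giving
\[
P^{-4\xi}<\Delta_Z(\balp)^4\le\bE\,e\bigl(g(x_i,x_k)-g(x_i',x_k)-g(x_i,x_k')+g(x_i',x_k')\bigr),
\]
where the average is over all $n+2$ variables. The coefficient of $\bx^\bj$ in this phase is $\balp\cdot\bc_\bj$. By Lemma \ref{inverse}, there is a positive integer $q_\bj\le P^{4C_0\xi}$ with $\|q_\bj\balp\cdot\bc_\bj\|\le P^{4C_0\xi-d}$.

Put $q=\prod_\bj q_\bj\le P^{C_1\xi}$. The point $(q\balp\cdot\bc_\bj)_\bj$ of $\cV$ is then within $P^{C_1\xi-d}\le1/P$ of an integer vector $\bfm$, and $|\bfm|\ll P^{(C_1+1)\xi}$. As $P$ is $\omega$-good, \eqref{params} forces $\bfm=\bzero$. Hence $|\balp|\ll P^{C_1\xi-d}$, which is incompatible with $\balp\in\fm$.
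\end{proof}

We cover $\fm$ by $O(T^R)$ unit cubes. Lemma \ref{minor1}, Theorem \ref{mean} and \eqref{params} give
\begin{equation}\label{arcs}
\int_\fm|S(\balp)|\d\balp\ll T^RP^{-c_2\xi-dR}\le P^{-dR-\delta},\qquad
\int_\fM|S(\balp)|\d\balp\ll P^{-dR}.
\end{equation}
Let $P^{-\delta}\le\eta\le P^{d-\theta}$, and take $K_\pm$ from Lemma \ref{kernel} with $m=R$. By Fourier inversion, $\cD(\btau,\eta)$ lies between the two quantities
\[ (2\eta)^{-R}P^n\int_{|\balp|\le T}S(\balp)\widehat K_\pm(\balp)e(-\balp\cdot\btau)\d\balp. \]
By \eqref{Khat}, the function $(2\eta)^{-R}\widehat K_\pm$ is bounded, and on $\fM$ it equals $1+O(P^{-\theta/2}+P^{-\delta})$. Since $\delta<\theta/2$, we conclude from \eqref{arcs} that
\[ \cD(\btau,\eta)=P^n\int_\fM S(\balp)e(-\balp\cdot\btau)\d\balp+O(P^{n-dR-\delta}). \]
The main term does not depend on $\eta$, and Theorem \ref{sets} follows.

\subsection{Density of values}
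We first verify that good scales exist.

\begin{lemma}\label{good}
If $R=1$ then there are infinitely many $\frac13$-good integers. If the coefficients of $\bF$ lie in a number field of degree $D$ then all large integers are $\frac1D$-good.
\end{lemma}

\begin{proof}
Let $R=1$, and choose $\bj,\bj'\in\cJ$ such that $\lambda=c_\bj/c_{\bj'}$ is irrational. Let $a/q$ be a convergent to $\lambda$ with $q$ large, and put $P=q^2$. Suppose that an integer vector $\bfm$, with $|\bfm|\le q^{2/3}$, is within $1/P$ of the point of $\cV$ given by $\alpha$. Then $m_\bj-\lambda m_{\bj'}\ll q^{-2}$, so $qm_\bj-am_{\bj'}\ll q^{-1/3}$. This integer must vanish. Thus $q\mid m_{\bj'}$, and so $m_{\bj'}=0$. Now $\alpha\ll1/P$, whence $\bfm=\bzero$.

In the second case, $\cV$ is cut out by linear forms whose coefficients are integers of the field. If $\bfm\ne\bzero$ is integral then $\bfm\notin\cV$, so one of these forms is nonzero at $\bfm$. Taking its norm shows that the distance from $\bfm$ to $\cV$ is $\gg|\bfm|^{1-D}$. This exceeds $1/P$ when $|\bfm|\le P^{1/D}$ and $P$ is large.
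\end{proof}

We can now prove Corollary \ref{thin}. Take $\omega$ from Lemma \ref{good}, let $\delta_1$ be given by Theorem \ref{sets} with $\theta/2$ in place of $\theta$, and put $\delta=\delta_1/(n+1)$. By homogeneity, $\bF$ has a nonsingular zero in $(2c,1/2)^n$ for some $c>0$. Let $P$ be a large $\omega$-good integer, and define $\cD$ using the sets $\cA_i\cap(cP,P]$.

By the implicit function theorem, the set of $\bt\in(2c,1/2)^n$ with $|\bF(\bt)|<\frac12P^{-\theta/2}$ has measure $\gg P^{-R\theta/2}$. Its dilate by $P$ therefore meets $\gg P^{n\theta-R\theta/2}$ cubes in a grid of mesh $P^{1-\theta}$. On each of these cubes we have
\[ |\bff(\bx)-\btau|\le\tfrac12P^{d-\theta/2}+O(P^{d-\theta})+|\btau|<P^{d-\theta/2}. \]
By \eqref{spread}, each contains $\gg P^{n(1-\theta-\delta)}$ points of our product set. Hence
\[ \cD(\btau,P^{d-\theta/2})\gg P^{n-dR-n\delta}. \]
As $n\delta<\delta_1$, Theorem \ref{sets} gives $\cD(\btau,P^{-\delta})>0$. Thus there is a solution with $cP<|\bx|\le P$. Since $P$ can be arbitrarily large, the corollary is proved.

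\section{An asymptotic formula}\label{af}

In this section we prove Theorem \ref{primes}. Let $\bff$ have type $r$, so that $S(\balp;\ba)$ has period one in each of $\alpha_1,\ldots,\alpha_r$. Fix $T\ge\max(1,1/\eta)$, and put
\[ \fU=(\bR/\bZ)^r\times[-T,T]^{R-r}. \]
Let $\vartheta(x)=\log x$ if $x$ is prime, and $\vartheta(x)=0$ otherwise. Our first step is to replace $\vartheta$ by a periodic weight. We do so in stages, in order that no power of $\log P$ is lost.

\begin{lemma}\label{replace}
There exists $c_3>0$ such that if $2\le w\le w'\le z(P)$ then
\begin{equation}\label{rep1}
P^{dR}\int_\fU|S(\balp;\Lambda_{w'})-S(\balp;\Lambda_w)|\d\balp\ll w^{-c_3}
\end{equation}
and
\begin{equation}\label{rep2}
P^{dR}\int_\fU|S(\balp;\vartheta)-S(\balp;\Lambda_w)|\d\balp\ll w^{-c_3}+(\log P)^{-1}.
\end{equation}
The implicit constants do not depend on $w$ or $w'$.
\end{lemma}

\begin{proof}
Let $|a|,|a'|\le A$, where $A\ge1$. Changing one weight at a time, we write $S(\balp;a')-S(\balp;a)$ as a sum of $n$ terms, in the $i$th of which $x_i$ carries the weight $a'-a$. After dividing all weights by $2A$, this term has $\Delta_{\{i\}}(\balp)\le\|a'-a\|_*$ for every $\balp$. Theorem \ref{mean} now gives
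\begin{equation}\label{lipschitz}
P^{dR}\int_\fU|S(\balp;a')-S(\balp;a)|\d\balp\ll A^n\|a'-a\|_*^{c_2}.
\end{equation}

Put $w_0=w$ and $w_{j+1}=\min(w_j^2,w')$, stopping on reaching $w'$. By \eqref{lipschitz} and Lemma \ref{cramer}, the step from $w_j$ to $w_{j+1}$ contributes $O((\log w_j)^nw_j^{-c_1c_2})$. Summing over $j$ gives \eqref{rep1}, with $c_3=c_1c_2/2$.

Prime powers contribute $O(P^{-1/2})$ to $\|\Lambda-\vartheta\|_*$. By Lemma \ref{cramer}, the quantity $\|\vartheta-\Lambda_z\|_*$ is therefore smaller than any fixed power of $1/\log P$. We obtain \eqref{rep2} by applying \eqref{lipschitz} to $\vartheta$ and $\Lambda_z$, with $A\ll\log P$, and then \eqref{rep1} with $w'=z$.
\end{proof}

Next we consider the major arcs. Fix $w$ and $\bb\in(\bQ/\bZ)^r$, and let $C_w(\bb)$ be the mean value of the periodic function $\Lambda_w(x_1)\cdots\Lambda_w(x_n)e(\bb\cdot\bff(\bx))$. On splitting into residue classes and recognising Riemann sums, we find that
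\begin{equation}\label{major}
S(\bb+P^{-d}\bgam;\Lambda_w)\to C_w(\bb)I(\bgam)\qquad(P\to\infty),
\end{equation}
uniformly for bounded $\bgam$. For a finite set $\cB\subseteq(\bQ/\bZ)^r$ and $L\ge1$, let $\fM(\cB,L)$ be the union of the cubes $|\balp-\bb|\le LP^{-d}$ over $\bb\in\cB$. These cubes are disjoint when $P$ is large.

Integrate $|S(\balp;\Lambda_w)|$ over $\fM(\cB,L)$, apply Theorem \ref{mean} and \eqref{major}, and let $P\to\infty$. As $\cB$ and $L$ are arbitrary, this shows that
\[ \sum_\bb|C_w(\bb)|\int_{\bR^R}|I(\bgam)|\d\bgam<\infty. \]
Neither factor is zero, because $C_w(\bzero)=I(\bzero)=1$ and $I$ is continuous. Hence both are finite. The same argument, applied to \eqref{rep1}, gives $\sum_\bb|C_{w'}(\bb)-C_w(\bb)|\ll w^{-c_3}$ for all $w'\ge w$. Once $w'$ exceeds the order of $\bb$ we have $C_{w'}(\bb)=C(\bb)$, so Fatou's lemma yields
\begin{equation}\label{series}
\sum_\bb|C(\bb)-C_w(\bb)|\ll w^{-c_3}.
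\end{equation}
Thus $\fS$ and $\fJ$ converge absolutely and are bounded, and $\fJ$ is continuous.

The irrationality in the definition of type enters on the minor arcs.

\begin{lemma}\label{minor2}
Fix $w\ge2$ and $\sigma\in(0,1)$. There exist $\cB$ and $L$ such that, for all large $P$,
\[
P^{dR}\int_{\fU\setminus\fM(\cB,L)}|S(\balp;\Lambda_w)|\d\balp\ll(\log w)^n\sigma^{c_2}.
\]
The implicit constant does not depend on $w$ or $\sigma$.
\end{lemma}

\begin{proof}
Define $\Delta_{\{i\}}$ using the weight $1_{(x,W)=1}$. By Theorem \ref{mean}, it suffices to find $\cB$ and $L$ such that $\balp\in\fM(\cB,L)$ whenever $|\balp|\le T$ and $\Delta_{\{i\}}(\balp)>\sigma$ for all $i$. In what follows, constants may depend on $w$ and $\sigma$.

Our weight is a linear combination of the functions $e(kx/W)$, for $1\le k\le W$, with coefficients of modulus at most one. Fix $i$. By the triangle inequality, there is some $k$ for which $g(x_i)=\balp\cdot\bff(\bx)+kx_i/W$ satisfies
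\[ \bE\,e(g(x_i)-g(x_i'))>(\sigma/W)^2, \]
the average being over all $n+1$ variables. If $j_i\ge1$, then the coefficient of $\bx^\bj$ in this phase differs from $\balp\cdot\bc_\bj$ by a multiple of $1/W$. We apply Lemma \ref{inverse} for each $i$. This gives a positive integer $q$, independent of $P$ and $\balp$, such that
\begin{equation}\label{near}
\|q\balp\cdot\bc_\bj\|\ll P^{-(j_1+\cdots+j_n)}\qquad(\bj\ne\bzero).
\end{equation}

Let $\ell$ be the linear map $\balp\mapsto(q\balp\cdot\bc_\bj)_{\bj\ne\bzero}$, which is injective. By \eqref{near}, the point $\ell(\balp)$ is within $O(1/P)$ of an integer vector $\bfm$, and $\bfm$ belongs to a fixed finite set. When $P$ is large, $\bfm$ must therefore lie in the image of $\ell$, say $\bfm=\ell(\bb)$. There are only finitely many such $\bb$. The non-constant coefficients of $\bb\cdot\bff$ are rational, so $b_{r+1}=\cdots=b_R=0$. As $F_1,\ldots,F_r$ are linearly independent integral forms, we also have $b_1,\ldots,b_r\in\bQ$. Finally, the inequalities \eqref{near} for the monomials of degree $d$ show that $|\balp-\bb|\ll P^{-d}$.
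\end{proof}

We are ready to evaluate $N(P,\btau)$. Let $K$ be either of the functions $K_\pm$ of Lemma \ref{kernel}, with $m=R-r$. If $r=R$, interpret $K$ and $\widehat K$ as $1$. For a weight $a$, put
\[
\cI(a)=P^{dR}\int_\fU S(\balp;a)\widehat K(\alpha_{r+1},\ldots,\alpha_R)e(-\balp\cdot\btau)\d\balp.
\]
By orthogonality and Fourier inversion, $P^{dR-n}N(P,\btau)$ lies between the two values of $\cI(\vartheta)$.

By \eqref{major}, the contribution of $\fM(\cB,L)$ to $\cI(\Lambda_w)$ is
\[
\widehat K(\bzero)\sum_{\bb\in\cB}C_w(\bb)e(-\bb\cdot\btau)\int_{|\bgam|\le L}I(\bgam)e(-P^{-d}\bgam\cdot\btau)\d\bgam+o(1),
\]
uniformly in $\btau$. In Lemma \ref{minor2} we may take $\sigma$ as small as we please, and then enlarge $\cB$ and $L$ at will. By absolute convergence, it follows that
\[
\cI(\Lambda_w)=\widehat K(\bzero)\,\fJ(P^{-d}\btau)\sum_\bb C_w(\bb)e(-\bb\cdot\btau)+o(1).
\]
Now \eqref{rep2} and \eqref{series} give
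\[ \cI(\vartheta)=\widehat K(\bzero)\fS(\btau)\fJ(P^{-d}\btau)+O(w^{-c_3})+o(1). \]
Since $w$ is arbitrary, the term $O(w^{-c_3})$ may be omitted. By \eqref{Khat} we have $\widehat K(\bzero)=(2\eta)^{R-r}+O(1/T)$, and $T$ too is arbitrary. This establishes the asymptotic formula.

It remains to discuss positivity. By Fourier inversion, $\fJ$ is the density of the image under $\bF$ of Lebesgue measure on $[0,1]^n$. Suppose that $\bF(\bt)=\bmu$ has a nonsingular solution in $(0,1)^n$. By the implicit function theorem, this measure gives mass $\gg h^R$ to the ball of radius $h$ about $\bmu$, for all small $h$. Hence $\fJ(\bmu)>0$.

By the Chinese remainder theorem and absolute convergence, $\fS(\btau)$ is the absolutely convergent product over primes $p$ of the densities
\[
\lim_{k\to\infty}\frac{p^{kr}}{\varphi(p^k)^n}\,\#\bigl\{\bx\in((\bZ/p^k\bZ)^\times)^n:f_j(\bx)\equiv\tau_j\bmod p^k\ \ (1\le j\le r)\bigr\}.
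\]
By Hensel's lemma, such a density is positive if there is a nonsingular solution in $(\bZ_p^\times)^n$. This completes the proof of Theorem \ref{primes}.

\begin{thebibliography}{99}

\bibitem{BG} V. Bentkus and F. G\"otze, \emph{Lattice point problems and distribution of values of quadratic forms}, Ann. of Math. (2) \textbf{150} (1999), 977--1027.

\bibitem{Bir} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A \textbf{265} (1962), 245--263.

\bibitem{BC} T. Bloom and J.-P. Calvi, \emph{On the multivariate transfinite diameter}, Ann. Polon. Math. \textbf{72} (1999), 285--305.

\bibitem{Cho} S. Chow, \emph{Birch's theorem with shifts}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{17} (2017), 449--483.

\bibitem{CM} B. Cook and \'A. Magyar, \emph{Diophantine equations in the primes}, Invent. Math. \textbf{198} (2014), 701--737.

\bibitem{DH} H. Davenport and H. Heilbronn, \emph{On indefinite quadratic forms in five variables}, J. London Math. Soc. \textbf{21} (1946), 185--193.

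\bibitem{dFEM} T. de Fernex, L. Ein and M. Musta\c{t}\u{a}, \emph{Bounds for log canonical thresholds with applications to birational rigidity}, Math. Res. Lett. \textbf{10} (2003), 219--236.

\bibitem{DR} L. DeMarco and R. Rumely, \emph{Transfinite diameter and the resultant}, J. Reine Angew. Math. \textbf{611} (2007), 145--161.

\bibitem{Fre} D. E. Freeman, \emph{Asymptotic lower bounds and formulas for Diophantine inequalities}, Number theory for the millennium, II, A K Peters, 2002, pp. 57--74.

\bibitem{GT} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. (2) \textbf{175} (2012), 465--540; erratum, \textbf{179} (2014), 1175--1183.

\bibitem{KMTT} B. Krause, H. Mousavi, T. Tao and J. Ter\"av\"ainen, \emph{Pointwise convergence of bilinear polynomial averages over the primes}, arXiv:2409.10510.

\bibitem{LX} J. Liu and S. Xie, \emph{Multiple Gauss sums}, arXiv:2604.03347.

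\bibitem{LZ} J. Liu and L. Zhao, \emph{On forms in prime variables}, arXiv:2105.12956.

\bibitem{Mar} G. A. Margulis, \emph{Discrete subgroups and ergodic theory}, Number theory, trace formulas and discrete groups (Oslo, 1987), Academic Press, 1989, pp. 377--398.

\bibitem{MSTT} K. Matom\"aki, X. Shao, T. Tao and J. Ter\"av\"ainen, \emph{Higher uniformity of arithmetic functions in short intervals I. All intervals}, Forum Math. Pi \textbf{11} (2023), e29.

\bibitem{Mul} W. M\"uller, \emph{Systems of quadratic Diophantine inequalities and the value distribution of quadratic forms}, Monatsh. Math. \textbf{153} (2008), 233--250.

\bibitem{Rad} J. Radon, \emph{Zur mechanischen Kubatur}, Monatsh. Math. \textbf{52} (1948), 286--300.

\bibitem{RMthesis} S. L. Rydin Myerson, \emph{Systems of forms in many variables}, D.Phil. thesis, University of Oxford, 2016.

\bibitem{RM} S. L. Rydin Myerson, \emph{Quadratic forms and systems of forms in many variables}, Invent. Math. \textbf{213} (2018), 205--235.

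\bibitem{Sch} W. M. Schmidt, \emph{Diophantine inequalities for forms of odd degree}, Adv. Math. \textbf{38} (1980), 128--151.

\bibitem{Ste} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\bibitem{TT} T. Tao and J. Ter\"av\"ainen, \emph{Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions}, arXiv:2107.02158.

\bibitem{Vaa} J. D. Vaaler, \emph{Some extremal functions in Fourier analysis}, Bull. Amer. Math. Soc. (N.S.) \textbf{12} (1985), 183--216.

\bibitem{Vau} R. C. Vaughan, \emph{Diophantine approximation by prime numbers, II}, Proc. London Math. Soc. (3) \textbf{28} (1974), 385--401.

\end{thebibliography}
\end{document}
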